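\documentclass[11pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,cite,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\length}{length}

\begin{document}

\title[Critical regularity in the Verjovsky conjecture]{On the critical regularity in the Verjovsky conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a codimension one Anosov flow in dimension $n\geq 4$ is orbit equivalent to the suspension of a toral automorphism if, for some $\theta>1/(n-2)$, its weak stable foliation is $C^{1+\theta}$ or its strong stable bundle is $\theta$-H\"older. No invariant volume or bunching is assumed. In dimension four the statement fails for every $\theta<1/2$, so $1/2$ is the critical exponent for the Verjovsky conjecture.
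\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
A flow $\varphi_t$ on a closed connected $n$-manifold $M$, generated by a nonvanishing vector field $X$, is \textit{Anosov} if there are an invariant splitting $TM=E^s\oplus\R X\oplus E^u$ and constants $C,c>0$ such that
\[
\|D\varphi_t|_{E^s}\|\leq Ce^{-ct},\qquad \|D\varphi_{-t}|_{E^u}\|\leq Ce^{-ct}\qquad (t\geq 0).
\]
It has \textit{codimension one} if $E^s$ or $E^u$ is a line bundle. Reversing time if necessary, we always take $\dim E^u=1$. We write $W^s$, $W^u$ and $W^{cs}$ for the foliations tangent to $E^s$, $E^u$ and $E^{cs}=E^s\oplus \R X$.

Verjovsky conjectured in the 1970s that for $n\geq4$ every such flow has a global cross section. By the theorem of Franks and Newhouse \cite{fra70,new70}, it would then be orbit equivalent to the suspension of a hyperbolic toral automorphism. Verjovsky proved that these flows are transitive \cite{ver74}, Plante treated solvable fundamental groups \cite{pla81}, and Asaoka reduced the conjecture to volume preserving flows \cite{asa08}. Recently Fenley, Mann and Potrie \cite{fmp26} disproved it, with examples on circle bundles over hyperbolic $3$-manifolds.

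A main line of positive results concerns the regularity of the invariant bundles. The bundle $E^{cs}$ is always $C^{1+\theta}$ and $E^s$ is always $\theta$-H\"older, for some small $\theta>0$ depending on the flow \cite{hps77,has94}. Ghys \cite{ghy88} proved the conjecture for volume preserving flows when $E^{cs}$ is $C^2$ or $E^s\oplus E^u$ is $C^1$. Simi\'c weakened the second condition to Lipschitz continuity \cite{sim96}, and then obtained the following.

\begin{theorem}[Simi\'c \cite{sim97}]\label{simic}
A volume preserving codimension one Anosov flow in dimension $n\geq4$ has a global cross section if $E^{cs}$ is $C^{1+\theta}$ for all $\theta<1$, or if $E^s\oplus E^u$ is $\theta$-H\"older for all $\theta<1$.
\end{theorem}

By \cite{fmp26}, some hypothesis of this kind is necessary. This leaves the problem of deciding how much regularity makes the conjecture true. We show that any exponent above $1/(n-2)$ is enough.

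\begin{theorem}\label{tA}
Let $\varphi_t$ be a $C^\infty$ codimension one Anosov flow in dimension $n\geq4$. Suppose that the foliation $W^{cs}$ is $C^{1+\theta}$ for some $\theta>1/(n-2)$. Then $\varphi_t$ has a global cross section. The return map is topologically conjugate to a hyperbolic toral automorphism, and all its periodic points have the same unstable Lyapunov exponent.
\end{theorem}

\begin{theorem}\label{tB}
Let $\varphi_t$ be a $C^\infty$ codimension one Anosov flow in dimension $n\geq4$. Suppose that $E^s$ is $\theta$-H\"older for some $\theta>1/(n-2)$. Then $\varphi_t$ is topologically conjugate to a constant roof suspension of a hyperbolic toral automorphism.
\end{theorem}

The hypothesis of Theorem \ref{tA} means that $W^{cs}$ has a $C^{1+\theta}$ foliated atlas, and it holds if $E^{cs}$ is $C^{1+\theta}$. The hypothesis of Theorem \ref{tB} holds if $E^s\oplus E^u$ is $\theta$-H\"older. The exponent cannot be lowered in either theorem:

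\begin{theorem}\label{tC}
Let $n\geq4$ and $0<\theta<1/(n-2)$. There is a $C^\infty$ codimension one Anosov flow in dimension $n$ for which $E^{cs}$ is $C^{1+\theta}$, $E^s$ is $\theta$-H\"older, and the conclusions of Theorems \ref{tA} and \ref{tB} both fail. If $n=4$, the flow can be chosen without a global cross section.
\end{theorem}

\begin{remark}
We do not decide the endpoint $\theta=1/(n-2)$. For $n\geq5$ our examples do have cross sections. What fails for them is the constancy of the Lyapunov exponent and of the roof.
\end{remark}

In the dimension of the counterexamples of \cite{fmp26}, this determines the critical exponent:

\begin{corollary}
In dimension four, the Verjovsky conjecture for flows with a $C^{1+\theta}$ weak stable foliation is true if $\theta>1/2$ and false if $\theta<1/2$. The same holds for flows with a $\theta$-H\"older strong stable bundle.
\end{corollary}

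Our starting point is the argument that Zhang \cite{zha23}, following Ghys \cite{ghy95}, used for uniformly quasiconformal Anosov diffeomorphisms. There the stable holonomies are read in non-stationary linearizing charts, and their Schwarzian derivative is viewed as a function on a stable disc. The diameters of its values on the pieces of a fine dynamical subdivision have bounded sum, and a covering dimension argument forces it to vanish.

We apply this scheme to the logarithm of the derivative of the holonomy, which in suitable charts is the temporal distance. Now only the $(1/\theta)$-th powers of the diameters have bounded sum. Covering dimension then gives less, namely a nontrivial continuum along which the temporal distance vanishes. The second half of the proof shows that one such continuum forces vanishing everywhere. Otherwise, recurrence would let us reproduce all temporal distance functions of the flow near each point of a single stable leaf, and a leaf is too small to contain them.

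The rescaling in Lemma \ref{dense} is modeled on the construction of local flows for non-discrete groups by Nakai \cite{nak94} and Rebelo \cite{reb99}. The final count is in the spirit of \cite{fhor15}. Temporal distance functions were used to separate points of stable leaves by Gogolev and Rodriguez Hertz \cite{grh23}, in the volume preserving case.

\medskip

\noindent\textbf{Organization of this paper.} Section 2 recalls facts on codimension one flows and fixes the linearizing charts. Section 3 introduces the temporal distance and proves the basic estimates. Theorems \ref{tA} and \ref{tB} are proved in Section 4, and Theorem \ref{tC} in Section 5.

\section{Some dynamical preliminaries}
In Sections 2--4, $\varphi_t$ is a $C^\infty$ codimension one Anosov flow and $m:=n-2=\dim E^s\geq2$. We may assume $\theta<1$. Let $g_t$ be the flow of $X/\lambda$, where $\lambda$ is a positive $C^1$ function. It is an Anosov flow with the same weak foliations as $\varphi_t$. From now on $W^s$ and $W^u$ denote the strong foliations of $g_t$. They are \textit{jointly integrable} if $W^u_{\mathrm{loc}}(y)$ meets $W^s_{\mathrm{loc}}(x')$ whenever $y\in W^s_{\mathrm{loc}}(x)$ and $x'\in W^u_{\mathrm{loc}}(x)$ are close enough to $x$.

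\begin{proposition}\label{facts}
The following hold.
\begin{enumerate}
\item The bundle $E^{cs}$ is $C^1$ \cite{hps77}.
\item The flow is transitive. In the universal cover $\widetilde M$, a strong unstable leaf meets a weak stable leaf at most once, and an orbit meets a strong stable leaf at most once \cite{ver74}.
\item If $W^s$ and $W^u$ are not jointly integrable, then $g_t$ is topologically mixing and every leaf of $W^u$ is dense \cite{pla72,bow72}.
\end{enumerate}
\end{proposition}

The next lemma is due to Plante \cite{pla72}. We include the argument because $g_t$ is only $C^1$.

\begin{lemma}\label{plante}
Suppose that $W^s$ and $W^u$ are jointly integrable. Then there is a smooth global cross section whose return map is topologically conjugate to a hyperbolic toral automorphism $A$. For some $c>0$, the flow $g_t$ is topologically conjugate to the suspension of $A$ with roof $c$, and a periodic orbit crossing the section $k$ times has period $ck$.
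\end{lemma}

\begin{proof}
Near each point there is a continuous function $\chi$ that is constant on the plaques of $W^s$ and $W^u$ and satisfies $\chi\circ g_t=\chi+t$. It is unique up to a constant. These functions glue to a function $\chi$ on $\widetilde M$, which deck transformations change by constants. This defines a class $[\chi]\in H^1(M,\R)$.

Write $\chi$ as the sum of a primitive of a smooth closed form on $M$ and a continuous function on $M$. The latter is continuously differentiable along $X$, so it can be approximated, together with its $X$-derivative, by smooth functions \cite{sch57}. We obtain a smooth closed form that is positive on $X$. Perturbing it to have rational periods gives a connected global cross section.

By \cite{fra70,new70}, the return map is conjugate to a hyperbolic toral automorphism $A$. Since $A-I$ is invertible, $H^1(M,\R)=\R$. Hence $[\chi]$ is $c$ times the class of the section, for some $c>0$. So the return time is continuously cohomologous to $c$, and the remaining assertions follow.
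\end{proof}

We call $g_t$ \textit{normalized} if there is a continuous flow $u_r$ on $M$ whose orbits are the leaves of $W^u$ and which satisfies
\begin{equation}\label{comm}
g_t\circ u_r=u_{e^tr}\circ g_t .
\end{equation}
The maps $r\mapsto u_rx$ are then non-stationary linearizing charts. We use two known normalizations, both for orientable $E^u$.

\medskip

\noindent\textbf{Synchronization} \cite{par86}. Let $\beta_0$ be a $C^1$ one-form with kernel $E^{cs}$, and write $\varphi_t^*\beta_0=J_t\beta_0$. For large $T$, the $C^1$ function $\lambda=T^{-1}\log J_T$ is positive. The form $\beta=\exp\bigl(T^{-1}\int_0^T\log J_v\,dv\bigr)\beta_0$ satisfies
\[
\varphi_t^*\beta=\exp\Bigl(\int_0^t\lambda\circ\varphi_v\,dv\Bigr)\beta .
\]
Since $\beta(X)=0$, the flow of $X/\lambda$ satisfies $g_t^*\beta=e^t\beta$. Parametrizing its strong unstable leaves by $\beta$ gives \eqref{comm}. If $E^u$ is not orientable, the forms are defined up to sign, and $\lambda$ and $g_t$ are still defined on $M$.

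\medskip

\noindent\textbf{Margulis parametrization} \cite{mar70,mar75}. If $\varphi_t$ is topologically mixing, rescale time by a constant so that the topological entropy is $1$. Parametrizing the strong unstable leaves by the Margulis measures gives \eqref{comm}.

\section{Temporal distance}
Let $g_t$ be normalized. Let $d^s$ be the distance along $W^s$ for an adapted metric, so that $g_t$ strictly contracts $d^s$ for $t>0$. A \textit{stable pair} is a pair $(x,y)$ with $y\in W^s(x)$. Stable pairs are said to converge if they converge in $M\times M$ with $d^s$ bounded.

Lift a stable pair to one strong stable leaf of $\widetilde M$. If $W^{cs}(u_rx)$ meets $W^u(y)$ in $\widetilde M$, Proposition \ref{facts}(2) gives unique numbers $h_{xy}(r)$ and $\Delta_{xy}(r)$ with
\[
u_{h_{xy}(r)}\,y\in W^s\bigl(g_{\Delta_{xy}(r)}u_rx\bigr).
\]
Thus $h_{xy}$ is the weak stable holonomy in the linearizing charts, and $\Delta_{xy}$ is the \textit{temporal distance}. Both vanish at $0$. By continuity of the foliations, they are defined on an open set of triples $(x,y,r)$ and are continuous there. For $\tau$ in the domain of $h_{xy}$, we can slide $(x,y)$ to the stable pair
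\[
(x^\tau,y^\tau):=\bigl(u_\tau x,\ g_{-\Delta_{xy}(\tau)}u_{h_{xy}(\tau)}y\bigr),
\]
which depends continuously on $(x,y,\tau)$.

\begin{lemma}
For $x,y,z$ in one strong stable leaf, the following hold wherever the right-hand sides are defined:
\begin{align}
\Delta_{g_tx\,g_ty}(e^tr)&=\Delta_{xy}(r),\label{scale}\\
\Delta_{xz}(r)&=\Delta_{xy}(r)+\Delta_{yz}(h_{xy}(r)),\label{cocycle}\\
\Delta_{x^\tau y^\tau}(r)&=\Delta_{xy}(\tau+r)-\Delta_{xy}(\tau),\label{slide}\\
h_{xy}'(r)&=e^{\Delta_{xy}(r)}.\label{deriv}
\end{align}
\end{lemma}

\begin{proof}
The first three identities follow from the definition and \eqref{comm}. So do
\[
h_{g_tx\,g_ty}(e^tr)=e^th_{xy}(r),\qquad
h_{x^\tau y^\tau}(r)=e^{-\Delta_{xy}(\tau)}\bigl(h_{xy}(\tau+r)-h_{xy}(\tau)\bigr).
\]
In the first of these, take $e^t=1/|r|$ and let $r\to0$. Then $d^s(g_tx,g_ty)\to0$, so $h_{g_tx\,g_ty}(\pm1)\to\pm1$ by compactness. Hence $h_{xy}'(0)=1$ for every stable pair. Applying this to $(x^\tau,y^\tau)$ gives \eqref{deriv}.
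\end{proof}

Fix a small $\delta_0>0$. Following Hamenst\"adt \cite{ham89}, set $\rho(x,x)=0$, and set $\rho(x,y)=e^{-t}$ if $d^s(g_{-t}x,g_{-t}y)=\delta_0$. For some $K\geq1$,
\begin{equation}\label{rho}
\rho(g_tx,g_ty)=e^{-t}\rho(x,y),\qquad \rho(x,z)\leq K\max\{\rho(x,y),\rho(y,z)\}.
\end{equation}
We take $\delta_0$ so small that stable discs of radius $2\delta_0$ lie well inside the charts used below, and that
\begin{equation}\label{small}
\rho(x,y)\leq1\ \Longrightarrow\ \Delta_{xy}\text{ is defined and }|\Delta_{xy}|\leq\tfrac1{10}\text{ on }[-4,4].
\end{equation}
By compactness, there is $L_0\geq1$ such that $\rho(x^\tau,y^\tau)\leq L_0$ whenever $\rho(x,y)\leq1$ and $|\tau|\leq1$.

Let $\ell(x,r)$ be the Riemannian length of the unstable arc from $x$ to $u_rx$. Our regularity hypotheses enter only through the estimate
\begin{equation}\label{H}
|\Delta_{xy}(r)|\leq C\,\ell(x,r)^\theta\qquad\text{for }\rho(x,y)\leq1,\ |r|\leq1 .
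\end{equation}

\begin{lemma}\label{holder}
The estimate \eqref{H} holds for the synchronization if $W^{cs}$ is $C^{1+\theta}$. It holds for the Margulis parametrization if $E^s$ is $\theta$-H\"older.
\end{lemma}

\begin{proof}
By \eqref{small} we may assume that $r$ is small. Put $x'=u_rx$, $y'=u_{h_{xy}(r)}y$ and $\ell=\ell(x,r)$. Since $W^{cs}$ is $C^1$, we have $\dist(y,y')\leq C\ell$.

In the first case, write locally $\beta=e^b\,dz$, where $z$ is a $C^{1+\theta}$ submersion defining $W^{cs}$. Then $b$ is $\theta$-H\"older. Differentiating $z(y')=z(x')$ in $r$ and using \eqref{deriv} gives $\Delta_{xy}(r)=b(y')-b(x')$. This vanishes at $r=0$, so \eqref{H} follows.

In the second case, take a $\theta$-H\"older one-form $\kappa$ that vanishes on $E^s$ and equals $1$ on the generator of $g_t$. Then $\Delta_{xy}(r)$ is the integral of $\kappa$ along any path from $x'$ to $y'$ in their weak stable plaque. Join $x$ to $y$ by a smooth path $\gamma:[0,1]\to W^s_{\mathrm{loc}}(x)$ of bounded speed. In a smooth chart where the weak stable plaques are graphs, move $\gamma$ vertically to a path $\gamma_1$ in the plaque of $x'$. Since $E^{cs}$ is $C^1$, Gronwall's inequality shows that $\gamma_1$ is $C\ell$-close to $\gamma$ in the $C^1$ norm. Its endpoints are within $C\ell$ of $x'$ and $y'$. Therefore
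\[
\Delta_{xy}(r)=\int_{\gamma_1}\kappa+O(\ell)=\int_\gamma\kappa+O(\ell^\theta)=O(\ell^\theta).\qedhere
\]
\end{proof}

The next lemma plays the role of the Markov partition in \cite{ghy95,zha23}.

\begin{lemma}\label{pack}
There is $C>0$, and for each $k\geq1$ there is $C_k>0$, such that the following holds for all sufficiently small $\eps>0$ (depending on $k$). Let $\{y_i\}$ be points of one strong stable leaf with $\eps\leq\rho(y_i,y_j)<1$ for $i\neq j$, and put $p_i=g_{\log\eps}\,y_i$. Then there are at most $C/\eps$ points, and
\[
\sum_i\length\bigl(u_{[-k\eps,k\eps]}\,p_i\bigr)\leq C_k .
\]
\end{lemma}

\begin{proof}
Put $T=-\log\eps$. By compactness, there is $c>0$ such that $\rho(x,y)=1$ implies $\dist(x,y)>c$ in $M$. By \eqref{rho}, for $i\neq j$ there is $t\in[0,T]$ with $\dist(g_tp_i,g_tp_j)>c$.

Cover $M$ by finitely many small sets $V$. For each one, let $\pi_V$ be the projection of a neighborhood of $\overline V$ along weak stable plaques to a compact unstable arc $I_V$. We take the plaques so small that the forward orbits of two points in one plaque stay within $c/3$ of each other. On unstable arcs, $\pi_V$ is uniformly bi-Lipschitz for the length, because $W^{cs}$ is $C^1$. It is also uniformly bi-Lipschitz for the parameter $r$, by \eqref{comm} and \eqref{deriv}.

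Choose $\eta>0$ with $\dist(x,u_rx)<c/3$ for all $x$ and $|r|\leq\eta$. Suppose that $p_i,p_j\in V$ and that the arcs $u_{[-\eta\eps,\eta\eps]}p_i$ and $u_{[-\eta\eps,\eta\eps]}p_j$ have intersecting projections. By \eqref{comm}, $\dist(g_tp_i,g_tp_j)<c$ for all $t\in[0,T]$, so $i=j$.

Hence the points $\pi_V(p_i)$, for $p_i\in V$, are separated by a fixed multiple of $\eps$ in the parameter of $I_V$. This bounds their number. It also shows that the projections of the arcs $u_{[-k\eps,k\eps]}p_i$ overlap with multiplicity bounded in terms of $k$, which bounds the sum of their lengths.
\end{proof}

\section{Proof of Theorems \ref{tA} and \ref{tB}}
Throughout this section, $g_t$ is normalized and satisfies \eqref{H} with $m\theta>1$. We will show that $W^s$ and $W^u$ are jointly integrable.

A \textit{stable cube} is a $C^1$ embedded copy $D$ of $[0,1]^m$ in a strong stable leaf, with $\rho$-diameter less than $1$. Given a small $\eps$, choose a maximal set $\{y_i\}\subset D$ with $\rho(y_i,y_j)\geq\eps$ for $i\neq j$. The sets
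\[
B_i=\{y\in D:\rho(y_i,y)\leq\eps\}
\]
cover $D$, and Lemma \ref{pack} applies to their centers. We call them an \textit{$\eps$-subdivision} of $D$.

We need two facts from dimension theory \cite[Chapters IV, V and VII]{hw41}.

\medskip

\noindent\textbf{Fact 1} (Szpilrajn). \textit{A compact metric space of zero $m$-dimensional Hausdorff measure has finite open covers of arbitrarily small mesh in which no point lies in more than $m$ sets.}

\medskip

\noindent\textbf{Fact 2} (Lebesgue). \textit{If no member of a finite open cover of $[0,1]^m$ meets two opposite faces, then some point lies in $m+1$ members.}

\begin{lemma}\label{continuum}
There is an infinite subset $Z$ of a strong stable leaf such that, for all $y,z\in Z$, the function $\Delta_{yz}$ is defined and zero on all of $\R$.
\end{lemma}

\begin{proof}
Lift a stable cube $D$ to $\widetilde M$, and let $\mathcal L$ be the set of weak stable leaves of $\widetilde M$. For $k\geq1$, define $F_k:D\to\ell^\infty(\mathcal L)$ by
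\[
F_k(y)(S)=\begin{cases}\max\{k-|r|,0\}&\text{if }u_ry\in S,\\ 0&\text{if }W^u(y)\cap S=\emptyset.\end{cases}
\]

Fix $k$ and take an $\eps$-subdivision with $\eps$ small. Let $\ell_i$ be the length of $u_{[-2k\eps,2k\eps]}p_i$, where $p_i=g_{\log\eps}y_i$. Let $y\in B_i$. By \eqref{scale}, \eqref{small} and \eqref{H}, the function $\Delta_{y_iy}$ is defined on $[-2k,2k]$ and bounded there by $\min\{1/10,C\ell_i^\theta\}$. By \eqref{deriv}, on this interval $|h_{y_iy}(r)-r|\leq C'k\ell_i^\theta$, and the image of the interval contains $[-k,k]$. In particular, $F_k(y)$ and $F_k(y_i)$ both vanish on the leaves that miss $u_{[-2k,2k]}y_i$. It follows that
\[
\|F_k(y)-F_k(y_i)\|_\infty\leq C'k\,\ell_i^\theta .
\]
The same estimate for an arbitrary pair with $\rho\leq\eps$ shows that $F_k$ is continuous. By Lemma \ref{pack},
\[
\sum_i\bigl(\diam F_k(B_i)\bigr)^m\leq (2C'k)^m\,C_{2k}\,\max_i\ell_i^{\,m\theta-1}\longrightarrow0\qquad(\eps\to0).
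\]
So $F_k(D)$ has zero $m$-dimensional Hausdorff measure.

We claim that $F_k$ is constant on a continuum $Z_k$ that meets two opposite faces of $D$. Suppose not. By compactness of the space of subcontinua of $D$, there is $\eta>0$ such that no connected set whose image has diameter less than $\eta$ meets two opposite faces. Take a cover of $F_k(D)$ of mesh less than $\eta$ as in Fact 1. The components of the preimages of its members form an open cover of $D$, and a finite subcover contradicts Fact 2. This proves the claim.

Let $Z$ be the Hausdorff limit of a subsequence of the $Z_k$. It is a continuum that meets two opposite faces, so it is infinite. For $j\leq k$ we have $F_j=\max\{F_k-(k-j),0\}$. Hence every $F_j$ is constant on $Z$. For $y,z\in Z$, this means that $h_{yz}$ is defined on $\R$ and $|h_{yz}(r)|=|r|$. By \eqref{deriv}, $h_{yz}$ is the identity and $\Delta_{yz}=0$.
\end{proof}

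We now consider the optimal modulus of continuity of the temporal distance. For $0<r\leq2$, put
\[
\omega(r)=\sup\bigl\{|\Delta_{xy}(p)-\Delta_{xy}(q)|:\ \rho(x,y)\leq1,\ p,q\in[-1,1],\ |p-q|\leq r\bigr\}.
\]
This function is nondecreasing and subadditive. By \eqref{comm} and hyperbolicity, $\ell(x,r)\leq C|r|^a$ for $|r|\leq 1$ and some $a>0$. For small $|p-q|$, slide the pair by $p$, apply $g_{\log L_0}$, and use \eqref{H}. This gives $\omega(r)\leq Cr^{2\alpha}$ with $\alpha=a\theta/2$. In particular, $\omega$ is continuous.

If $\omega\equiv0$, then $W^s$ and $W^u$ are jointly integrable. \textit{Until the end of the proof of Proposition \ref{main}, we assume that they are not jointly integrable.} Then $\omega(r)>0$ for all $r>0$ by subadditivity, and the flow $u_r$ is minimal by Proposition \ref{facts}(3).

\begin{lemma}\label{notlip}
We have $\omega(r)/r\to\infty$ as $r\to0$.
\end{lemma}

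\begin{proof}
Otherwise the inequality $\omega(t)\leq\lceil t/r\rceil\omega(r)$ gives $\omega(t)\leq Ct$ for all $t$. Fix $x$ and $|r|\leq1$, and consider $f(y)=\Delta_{xy}(r)$ on the connected set $\{y:\rho(x,y)<1\}$. Take a stable cube in this set and an $\eps$-subdivision of it. For $y\in B_i$, \eqref{cocycle} and \eqref{scale} give
\[
|f(y)-f(y_i)|=|\Delta_{y_iy}(h_{xy_i}(r))|\leq\omega(2\eps)\leq2C\eps .
\]
By Lemma \ref{pack}, $\sum_i\diam f(B_i)$ is bounded independently of $\eps$.

Let $I_w$, $w\in[0,1]^{m-1}$, be the segments of the cube parallel to a given axis. The interval $f(I_w)$ is covered by those $f(B_i)$ for which $B_i$ meets $I_w$. Measuring $\diam B_i$ in the coordinates of the cube, we obtain
\[
\int\diam f(I_w)\,dw\leq\sum_i(\diam B_i)^{m-1}\diam f(B_i).
\]
Since $m\geq2$, the right side tends to $0$ with $\eps$. So $f$ is constant on every such segment, and hence locally constant. As $f(x)=0$, we get $\omega\equiv0$, a contradiction.
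\end{proof}

We regularize $\omega$ by setting
\[
\Omega(r)=r^\alpha\max_{0<t\leq r}t^{-\alpha}\omega(t).
\]
Then $\Omega\geq\omega$, and $\Omega(br)\leq b^\alpha\Omega(r)$ for $0<b\leq1$. Taking $r_j$ to be a point where $t^{-\alpha}\omega(t)$ is maximal on $(0,1/j]$, we obtain
\begin{equation}\label{touch}
r_j\to0,\qquad \Omega(r_j)=\omega(r_j).
\end{equation}
For $R>0$, define the seminorm
\[
\|f\|_R=\sup\Bigl\{\frac{|f(p)-f(q)|}{\Omega(|p-q|/R)}:\ p,q\in[-R,R],\ p\neq q\Bigr\},
\]
with $\|f\|_R=\infty$ if $f$ is not defined on all of $[-R,R]$. It is lower semicontinuous under uniform convergence. It satisfies
\begin{equation}\label{norm}
\|f\|_{bR}\leq b^\alpha\|f\|_R\quad(0<b\leq1),\qquad \|f\circ h\|_R\leq\|f\|_{2R},
\end{equation}
where $h$ is any $2$-Lipschitz function on $[-R,R]$ with $h(0)=0$. For a stable pair, put
\[
\sigma(x,y)=\inf\{1/R:\ \|\Delta_{xy}\|_R\leq1\}.
\]
This measures how much the linearizing charts at $x$ and $y$ differ. It vanishes on pairs of points of $Z$.

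\begin{lemma}\label{sigma}
After enlarging $K$, the following hold.
\begin{enumerate}
\item $\sigma(g_tx,g_ty)=e^{-t}\sigma(x,y)$, and $\sigma\leq\rho$.
\item If $R\sigma(x,y)<1$, then $\|\Delta_{xy}\|_R\leq(R\sigma(x,y))^\alpha$. In particular, $|\Delta_{xy}|\leq\Omega(1)(R\sigma(x,y))^\alpha$ on $[-R,R]$.
\item If $|\tau|\sigma(x,y)<1/2$, then $\sigma(x^\tau,y^\tau)\leq2\sigma(x,y)$.
\item $\sigma(y,x)\leq K\sigma(x,y)$, and $\sigma(x,z)\leq K\max\{\sigma(x,y),\sigma(y,z)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The scaling in (1) follows from \eqref{scale}. If $\rho(x,y)=1$, then $\|\Delta_{xy}\|_1\leq1$ because $\Omega\geq\omega$. So $\sigma\leq\rho$ by scaling. Part (2) follows from \eqref{norm}. By \eqref{slide}, $\|\Delta_{x^\tau y^\tau}\|_{R/2}\leq\|\Delta_{xy}\|_R$ for $|\tau|\leq R/2$, which gives (3).

For (4), suppose that $R\max\{\sigma(x,y),\sigma(x,z)\}\leq c$, where $c>0$ is a small constant. By (2), $\|\Delta_{xy}\|_R$ and $\|\Delta_{xz}\|_R$ are at most $1/2$, and $|\Delta_{xy}|\leq\log2$ on $[-R,R]$. Hence $h_{xy}^{-1}$ is defined and $2$-Lipschitz on $[-R/2,R/2]$. On this interval $h_{yz}=h_{xz}\circ h_{xy}^{-1}$ is defined, and
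\[
\Delta_{yz}=(\Delta_{xz}-\Delta_{xy})\circ h_{xy}^{-1}.
\]
By \eqref{norm}, $\|\Delta_{yz}\|_{R/2}\leq1$. Therefore
\[
\sigma(y,z)\leq(2/c)\max\{\sigma(x,y),\sigma(x,z)\}.
\]
Taking $z=x$ gives the first inequality in (4), and the second then follows.
\end{proof}

Next we use $Z$ to travel through all of $M$ along one strong stable leaf while hardly changing the chart.

\begin{lemma}\label{dense}
For every $\eps>0$ there is $L>0$ such that, for all $x,z\in M$, some $y\in W^s(x)$ satisfies
\[
\dist(y,z)\leq\eps,\qquad\sigma(x,y)\leq\eps,\qquad\rho(x,y)\leq L.
\]
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the set of limits in $M\times M$ of sequences of stable pairs with $\sigma\to0$. No bound on $d^s$ is required here. This set is closed. By Lemma \ref{sigma}(1) it is invariant under $g_t\times g_t$, and by Lemma \ref{sigma}(2) and (3) it is invariant under $u_\tau\times u_\tau$. We first show that $\mathcal R=M\times M$.

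Let $\eta>0$ be small. Take a large finite subset of $Z$, and flow it backward until all mutual $\rho$-distances exceed $1$. By the pigeonhole principle, two of the resulting points $x,y$ satisfy $\dist(x,y)<\eta$ in $M$. They also satisfy $\sigma(x,y)=0$. By local product structure, $y\in W^s(g_vu_\tau x)$, where $v$, $\tau$ and $d^s(y,g_vu_\tau x)$ tend to $0$ with $\eta$.

We have $\tau\neq0$. Indeed, if $\tau=0$, then $g_v$ preserves $W^s(x)$. This forces $v=0$, since there are no very short periodic orbits. But then $d^s(x,y)$ is small, contrary to $\rho(x,y)>1$.

Take $t=-\log|\tau|>0$. Then $(g_tx,g_ty)\in\mathcal R$, and $g_ty$ is close to $g_vu_{\pm1}g_tx$. Letting $\eta\to0$ along a subsequence, we find $(z,u_{\pm1}z)\in\mathcal R$ for some $z$ and one of the signs. By minimality of $u_r$, this holds for every $z$. Applying $g_t$ gives $(z,u_{\pm e^t}z)\in\mathcal R$ for all $z$ and $t$. Half-orbits of a minimal flow on a compact space are dense, so $\mathcal R=M\times M$.

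Now, for a small $\eta$, choose finitely many stable pairs $(x_j,y_j)$ with $\sigma(x_j,y_j)<\eta$ that form an $\eta$-dense subset of $M\times M$. Given $(x,z)$, take such a pair within $\eta$ of it. By local product structure, $x$ lies in the local stable leaf of a point $x'=g_vu_\tau x_j$, where $v$, $\tau$ and $\rho(x,x')$ tend to $0$ with $\eta$. Define $y$ by
\[
(x',y)=(g_vx_j^\tau,\ g_vy_j^\tau).
\]
By Lemma \ref{sigma}, $\sigma(x,y)\leq K\max\{\rho(x,x'),2e^{|v|}\eta\}$. By Lemma \ref{sigma}(2), $\Delta_{x_jy_j}(\tau)$ and $h_{x_jy_j}(\tau)$ tend to $0$ with $\eta$, and therefore so does $\dist(y,z)$. These estimates are uniform in $(x,z)$, so a fixed small $\eta$ gives the first two inequalities. The pairs $(x',y)$ come from finitely many pairs by sliding and flowing with $|\tau|,|v|\leq1$. Hence $\rho(x',y)$ is bounded, and so is $\rho(x,y)$.
\end{proof}

Consider the family of functions
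\[
\mathcal F=\{\Delta_{x^\tau y^\tau}:\ \rho(x,y)\leq1,\ |\tau|\leq1\}.
\]
Its members come from pairs with $\rho\leq L_0$. They are defined on $[-3,3]$, where they are equicontinuous and bounded by $1/5$.

\begin{lemma}\label{separated}
There are $\delta\in(0,1)$ and an infinite subset of $\mathcal F$ whose members have mutual $\|\cdot\|_1$-distances greater than $\delta$.
\end{lemma}

\begin{proof}
By \eqref{touch}, we can choose $f_j=\Delta_{x_jy_j}$ with $\rho(x_j,y_j)\leq1$, and points $p_j,p_j+t_j\in[-1,1]$ with $0<t_j\leq r_j$, such that
\[
|f_j(p_j+t_j)-f_j(p_j)|\geq\tfrac12\Omega(r_j).
\]
Fix $\eta\in(0,1)$, and suppose that $\|f_j(\tau+\cdot)-f_j\|_1<1/4$ for all $\tau\in[0,\eta]$. Then the increments
\[
f_j(p_j+(i+1)t_j)-f_j(p_j+it_j),\qquad 0\leq i\leq\eta/r_j,
\]
all have the same sign and have absolute value at least $\Omega(r_j)/4$. Summing them and using \eqref{small} gives $\eta\,\omega(r_j)/(4r_j)\leq1/5$. By Lemma \ref{notlip}, this fails for large $j$.

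So, along a subsequence, there are $\tau_j\to0$ for which the functions
\[
e_j=\bigl(f_j(\tau_j+\cdot)-f_j(\tau_j)\bigr)-f_j
\]
satisfy $\|e_j\|_1\geq1/4$. By \eqref{slide}, each $e_j$ is a difference of two members of $\mathcal F$. By equicontinuity, $e_j\to0$ uniformly on $[-1,1]$.

If the lemma were false, $\mathcal F$ would be totally bounded for $\|\cdot\|_1$, and a subsequence of $(e_j)$ would be Cauchy. Along it, lower semicontinuity would give
\[
\|e_j\|_1\leq\liminf_{i\to\infty}\|e_j-e_i\|_1\longrightarrow0,
\]
a contradiction.
\end{proof}

Lemma \ref{dense} lets us reproduce any finite part of this family near any point.

\begin{lemma}\label{branch}
There are constants $K_1,\delta_1>0$ with the following property. For every $N$ there is $L_N$ such that, for all $x\in M$ and $b>0$, there are $w_1,\dots,w_N\in W^s(x)$ with
\[
\rho(x,w_i)\leq L_Nb,\qquad\sigma(x,w_i)\leq K_1b,\qquad\sigma(w_i,w_j)\geq\delta_1b\quad(i\neq j).
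\]
\end{lemma}

\begin{proof}
Both $\rho$ and $\sigma$ are multiplied by $e^{-t}$ under $g_t$, so we may take $b=1$. Choose $N$ members $\Delta_{x_iz_i}$ of the set given by Lemma \ref{separated}, with $\rho(x_i,z_i)\leq L_0$. For small $\eps$, Lemma \ref{dense} gives $y_i\in W^s(x)$ with
\[
\dist(y_i,x_i)\leq\eps,\qquad \sigma(x,y_i)\leq\eps,\qquad \rho(x,y_i)\leq L(\eps).
\]
By continuity of $W^s$, we can choose $w_i\in W^s(y_i)$ with $\rho(y_i,w_i)\leq2L_0$ so that $(y_i,w_i)\to(x_i,z_i)$ as $\eps\to0$, uniformly in $x$. By Lemma \ref{sigma}(2),
\[
\Delta_{xw_i}=\Delta_{xy_i}+\Delta_{y_iw_i}\circ h_{xy_i}\longrightarrow\Delta_{x_iz_i},
\]
uniformly on $[-1,1]$ and uniformly in $x$. By lower semicontinuity, we can fix $\eps<1$, independent of $x$, so that $|\Delta_{xw_i}|\leq\log2$ on $[-1,1]$ and $\|\Delta_{xw_j}-\Delta_{xw_i}\|_1>\delta$ for $i\neq j$.

If $\sigma(w_i,w_j)<1/2$, then \eqref{cocycle}, \eqref{norm} and Lemma \ref{sigma}(2) give
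\[
\delta<\|\Delta_{w_iw_j}\circ h_{xw_i}\|_1\leq\|\Delta_{w_iw_j}\|_2\leq(2\sigma(w_i,w_j))^\alpha .
\]
So in every case $\sigma(w_i,w_j)\geq\delta_1:=\delta^{1/\alpha}/2$. Finally, $\sigma(x,w_i)\leq K_1:=2KL_0$ and $\rho(x,w_i)\leq L_N:=K\max\{L(\eps),2L_0\}$.
\end{proof}

The constants $K_1$ and $\delta_1$ do not depend on $N$, and this leads to the contradiction.

\begin{proposition}\label{main}
If $g_t$ is normalized and satisfies \eqref{H} with $m\theta>1$, then $W^s$ and $W^u$ are jointly integrable.
\end{proposition}

\begin{proof}
Suppose not, so that the preceding lemmas apply. Fix $b\in(0,1)$ with $Kb\leq1$ and $K^4K_1b<\delta_1$. Then fix $N>1/b$.

We build a tree in one strong stable leaf. Generation $0$ is a single point $x$. The children of a point of generation $j$ are the $N$ points given by Lemma \ref{branch} at scale $b^j$. For any chain $z_0,\dots,z_k$, Lemma \ref{sigma}(4) gives
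\[
\sigma(z_0,z_k)\leq\max_{0\leq i<k}K^{i+1}\sigma(z_i,z_{i+1}),
\]
and the same holds for $\rho$. As $Kb\leq1$, the whole tree lies within $\rho$-distance $KL_N$ of $x$. For the same reason, if $w$ has generation $j+1$ and $z$ is $w$ or a descendant of $w$, then $\sigma(w,z)\leq KK_1b^{j+1}$.

Let $z,z'$ be distinct vertices of generation $k$. They descend from, or equal, distinct children $w,w'$ of a vertex of some generation $j<k$. By Lemma \ref{sigma}(4),
\[
\delta_1b^j\leq\sigma(w,w')\leq K^3\max\{\sigma(w,z),\ \sigma(z,z'),\ \sigma(w',z')\}.
\]
By the choice of $b$, the first and third entries of the maximum are smaller than $K^{-3}\delta_1b^j$. Hence
\[
\rho(z,z')\geq\sigma(z,z')\geq K^{-3}\delta_1b^k .
\]

Apply a fixed map $g_t$ that makes the $\rho$-diameter of the tree less than $1$. Lemma \ref{pack} then gives $N^k\leq Cb^{-k}$ for all large $k$, with $C$ independent of $k$. This contradicts $N>1/b$.
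\end{proof}

\begin{proof}[Proof of Theorem \ref{tA}]
Let $g_t$ be the synchronization of $\varphi_t$. If $E^u$ is not orientable, lift it to the orientation double cover. By Lemma \ref{holder} and Proposition \ref{main}, its strong foliations are jointly integrable. This is a local property, so it holds on $M$.

Lemma \ref{plante} gives the cross section and the conjugacy of the return map. A periodic orbit crossing the section $k$ times has period $ck$ for $g_t$. Since $g_t^*\beta=e^t\beta$, its unstable multiplier has modulus $e^{ck}$. So every periodic point of the return map has unstable exponent $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tB}]
By Lemma \ref{plante}, it suffices to show that the strong foliations of $\varphi_t$ are jointly integrable. For this we may pass to a double cover and assume that $E^u$ is orientable. If they were not jointly integrable, the flow would be mixing by Proposition \ref{facts}(3), and it would have a Margulis parametrization. Lemma \ref{holder} and Proposition \ref{main} would then give a contradiction.
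\end{proof}

\section{Proof of Theorem \ref{tC}}
We say that an Anosov flow with $\dim E^u=1$ has \textit{rates} $(\mu,\lambda_1,\lambda_2)$ if these numbers are positive and, for some $C$ and all $t\geq0$,
\[
\|D\varphi_t|_{E^s}\|\leq Ce^{-\mu t},\qquad C^{-1}e^{\lambda_1t}\leq\|D\varphi_t|_{E^u}\|\leq Ce^{\lambda_2t}.
\]
We use the following case of the invariant section theorem.

\begin{proposition}[\cite{hps77,has94}]\label{section}
Let $0<\theta<1$. Suppose that a $C^\infty$ Anosov flow has rates with
\begin{equation}\label{bunch}
(1+\theta)\lambda_2<\lambda_1+\mu,\qquad\theta\lambda_2<\mu .
\end{equation}
Then $E^{cs}$ is $C^{1+\theta}$ and $E^s$ is $\theta$-H\"older.
\end{proposition}

Being Anosov with rates that satisfy \eqref{bunch} is a $C^1$-open condition on the vector field.

\medskip

\noindent\textbf{Examples in every dimension.} Let $m=n-2$ and $\theta<1/m$. Take a totally real number field of degree $m+1$. By Dirichlet's unit theorem, for each $T$ there is a unit whose logarithmic embedding is within a bounded distance of $T(m,-1,\dots,-1)$. Multiplication by this unit on the ring of integers defines an automorphism of $\mathbb T^{m+1}$. For large $T$, its suspension with roof $1$ is a codimension one Anosov flow with rates $\lambda_1=\lambda_2=mT+O(1)$ and $\mu=T-O(1)$. These satisfy \eqref{bunch}.

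Make a $C^1$-small smooth perturbation near one periodic orbit, changing its period and its unstable multiplier, and leave a neighborhood of a second periodic orbit untouched. Proposition \ref{section} applies to the new flow. The two orbits now have different periods per return and different unstable exponents per return. Since $H^1(M,\R)=\R$, this does not depend on the choice of cross section. So the conclusions of Theorems \ref{tA} and \ref{tB} both fail.

\medskip

\noindent\textbf{Examples without a cross section.} Let $n=4$ and $\theta<1/2$. The construction of Anosov flows from Cannon--Thurston maps is due to Fenley, Mann and Potrie \cite{fmp26}. We give a version of it that keeps track of the rates.

Let $\Gamma\backslash\mathbb H^3$ be a closed oriented hyperbolic manifold that fibers over the circle. The group $\Gamma$ acts minimally, preserving orientation, on the circle at infinity $S^1$ of the fiber. By \cite{ct07}, there is a continuous equivariant surjection $f:S^1\to\partial\mathbb H^3$ whose fibers have uniformly bounded cardinality.

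For $p\in\mathbb H^3$, let $\mathfrak m_p$ be the visual measure on $\partial\mathbb H^3$. Fix a base point $o$, and let $P(p,z)=(d\mathfrak m_p/d\mathfrak m_o)(z)$ be the Poisson kernel. The formula
\[
\nu_p(B)=\int\#\bigl(B\cap f^{-1}(z)\bigr)\,d\mathfrak m_p(z)
\]
defines nonzero finite atomless Borel measures on $S^1$. They satisfy $\gamma_*\nu_p=\nu_{\gamma p}$ and $d\nu_p(\xi)=P(p,f(\xi))\,d\nu_o(\xi)$. By minimality they have full support. Use $\nu_o$ to define the coordinate $\xi$ on $S^1$. Then $\Gamma$ acts on $S^1$ by $C^1$ diffeomorphisms, and the continuous form $\beta=P(p,f(\xi))\,d\xi$ on $\mathbb H^3\times S^1$ is $\Gamma$-invariant.

We give $M=\Gamma\backslash(\mathbb H^3\times S^1)$ a smooth structure as follows. Fix $\xi_0\in S^1$ and put
\[
\Theta(p,\xi)=\nu_p([\xi_0,\xi])/\nu_p(S^1)\in\R/\Z .
\]
The function $\Theta$ and all its $p$-derivatives are $C^1$ in $(p,\xi)$, and $\partial_\xi\Theta>0$. In the coordinates $(p,\Theta)$, an element $\gamma\in\Gamma$ acts by
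\[
(p,\Theta)\mapsto\bigl(\gamma p,\ \Theta+\Theta(\gamma p,\gamma\xi_0)\bigr),
\]
which is $C^\infty$. A horizontal vector field $Y(p,\xi)\in T_p\mathbb H^3$ becomes $(Y,d_p\Theta(Y))$ in these coordinates. So if $Y$ is $\Gamma$-invariant and $C^1$ in $(p,\xi)$, it defines a $C^1$ vector field on $M$.

Let $Y_0(p,\xi)$ be the unit vector at $p$ that points to $f(\xi)$. This field is $\Gamma$-invariant. On each leaf $\mathbb H^3\times\{\xi\}$ it satisfies
\[
\nabla_vY_0=-v\quad\text{for }v\perp Y_0,\qquad Y_0\log P(\cdot,f(\xi))=2 .
\]
Approximate $f$ uniformly by a $C^1$ map $f_1$, and let $Y_1(p,\xi)$ be the unit vector that points to $f_1(\xi)$. Choose a smooth compactly supported function $\zeta$ on $\mathbb H^3$ whose $\Gamma$-translates sum to $1$, and put $Y=\sum_{\gamma\in\Gamma}\gamma_*(\zeta Y_1)$. Then $Y$ is $\Gamma$-invariant and $C^1$. If $f_1$ is close to $f$, then $Y$ is uniformly $C^1$-close to $Y_0$ along the leaves.

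Let $E^h\subset TM$ be the bundle tangent to the leaves. The flow of $Y$ preserves the flag $\R Y\subset E^h\subset TM$. On $E^h/\R Y$, its infinitesimal expansion rates are $\langle\nabla_vY,v\rangle$ for horizontal unit vectors $v\perp Y$, and these are close to $-1$. On $TM/E^h$ with the norm $|\beta|$, the rate is $Y\log P$, which is close to $2$. The rates on the three graded pieces are thus near $0$, $-1$ and $2$. Since they are separated, the flag splits invariantly, by the usual geometric series.

Hence $Y$ generates a codimension one Anosov flow with rates $(1-\eps,2-\eps,2+\eps)$, where $\eps$ is as small as we wish. As $\theta<1/2$, these rates satisfy \eqref{bunch} for small $\eps$. Take a $C^\infty$ vector field that is $C^1$-close to $Y$. By Proposition \ref{section}, for its flow $E^{cs}$ is $C^{1+\theta}$ and $E^s$ is $\theta$-H\"older.

If this flow had a global cross section, $\pi_1(M)$ would be solvable by \cite{fra70,new70}. But $\pi_1(M)$ surjects onto $\Gamma$, which is not solvable. This completes the proof of Theorem \ref{tC}. \qed

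\begin{thebibliography}{99}

\bibitem{asa08} M. Asaoka, On invariant volumes of codimension-one Anosov flows and the Verjovsky conjecture, \textit{Invent. Math.} 174 (2008), 435--462.

\bibitem{bow72} R. Bowen, Periodic orbits for hyperbolic flows, \textit{Amer. J. Math.} 94 (1972), 1--30.

\bibitem{ct07} J. Cannon and W. Thurston, Group invariant Peano curves, \textit{Geom. Topol.} 11 (2007), 1315--1355.

\bibitem{fmp26} S. Fenley, K. Mann and R. Potrie, Exotic codimension one Anosov flows, arXiv:2605.25082, 2026.

\bibitem{fra70} J. Franks, Anosov diffeomorphisms, in \textit{Global Analysis}, Proc. Sympos. Pure Math. 14, Amer. Math. Soc., 1970, 61--93.

\bibitem{fhor15} J. Fraser, A. Henderson, E. Olson and J. Robinson, On the Assouad dimension of self-similar sets with overlaps, \textit{Adv. Math.} 273 (2015), 188--214.

\bibitem{ghy88} \'E. Ghys, Codimension one Anosov flows and suspensions, in \textit{Dynamical Systems, Valpara\'iso 1986}, Lecture Notes in Math. 1331, Springer, 1988, 59--72.

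\bibitem{ghy95} \'E. Ghys, Holomorphic Anosov systems, \textit{Invent. Math.} 119 (1995), 585--614.

\bibitem{grh23} A. Gogolev and F. Rodriguez Hertz, Smooth rigidity for codimension one Anosov flows, \textit{Proc. Amer. Math. Soc.} 151 (2023), 2975--2988.

\bibitem{ham89} U. Hamenst\"adt, A new description of the Bowen--Margulis measure, \textit{Ergodic Theory Dynam. Systems} 9 (1989), 455--464.

\bibitem{has94} B. Hasselblatt, Regularity of the Anosov splitting and of horospheric foliations, \textit{Ergodic Theory Dynam. Systems} 14 (1994), 645--666.

\bibitem{hps77} M. Hirsch, C. Pugh and M. Shub, \textit{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{hw41} W. Hurewicz and H. Wallman, \textit{Dimension Theory}, Princeton Univ. Press, 1941.

\bibitem{mar75} B. Marcus, Unique ergodicity of the horocycle flow: variable negative curvature case, \textit{Israel J. Math.} 21 (1975), 133--144.

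\bibitem{mar70} G. Margulis, Certain measures associated with U-flows on compact manifolds, \textit{Funct. Anal. Appl.} 4 (1970), 55--67.

\bibitem{nak94} I. Nakai, Separatrices for non solvable dynamics on $\mathbb C,0$, \textit{Ann. Inst. Fourier} 44 (1994), 569--599.

\bibitem{new70} S. Newhouse, On codimension one Anosov diffeomorphisms, \textit{Amer. J. Math.} 92 (1970), 761--770.

\bibitem{par86} W. Parry, Synchronisation of canonical measures for hyperbolic attractors, \textit{Comm. Math. Phys.} 106 (1986), 267--275.

\bibitem{pla72} J. Plante, Anosov flows, \textit{Amer. J. Math.} 94 (1972), 729--754.

\bibitem{pla81} J. Plante, Anosov flows, transversely affine foliations, and a conjecture of Verjovsky, \textit{J. London Math. Soc.} (2) 23 (1981), 359--362.

\bibitem{reb99} J. Rebelo, Ergodicity and rigidity for certain subgroups of $\mathrm{Diff}^\omega(S^1)$, \textit{Ann. Sci. \'Ecole Norm. Sup.} (4) 32 (1999), 433--453.

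\bibitem{sch57} S. Schwartzman, Asymptotic cycles, \textit{Ann. of Math.} (2) 66 (1957), 270--284.

\bibitem{sim96} S. Simi\'c, Lipschitz distributions and Anosov flows, \textit{Proc. Amer. Math. Soc.} 124 (1996), 1869--1877.

\bibitem{sim97} S. Simi\'c, Codimension one Anosov flows and a conjecture of Verjovsky, \textit{Ergodic Theory Dynam. Systems} 17 (1997), 1211--1231.

\bibitem{ver74} A. Verjovsky, Codimension one Anosov flows, \textit{Bol. Soc. Mat. Mexicana} (2) 19 (1974), 49--77.

\bibitem{zha23} J. Zhang, On the global product structure for uniformly quasiconformal Anosov diffeomorphisms, arXiv preprint, 2023.

\end{thebibliography}

\end{document}
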